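\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\sE}{\mathsf E}
\newcommand{\fe}{\mathfrak e}
\renewcommand{\d}{\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Stability of finite-gap solutions]{Conserved energies and stability for finite-gap solutions of the Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cnoidal waves of the Korteweg-de Vries equation, and more generally all its smooth real finite-gap solutions, are nonlinearly stable against perturbations in $H^s(\R)$, $s=-1,0,1,\dots$, up to a modulation of the phases with square integrable gradient. The estimate is uniform in time and needs no smallness. It comes from conserved energies, built from a renormalised transmission coefficient, which are equivalent to the square of a distance to the isospectral torus.
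\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Korteweg-de Vries equation on the line,
\begin{equation}\label{KdV}
\d_tq+\d_x^3q=6q\,\d_xq,\qquad q=q(t,x)\in\R .
\end{equation}
It describes long waves in shallow water, and its periodic travelling waves are the cnoidal waves. They are the case $g=1$ of the finite-gap solutions. Fix $g\ge1$ and a set
\[
\sE=[E_0,E_1]\cup[E_2,E_3]\cup\dots\cup[E_{2g},\infty),\qquad E_0<E_1<\dots<E_{2g}.
\]
To $\sE$ belong a real analytic function $U$ on $\T^g$ and vectors $\omega,\omega'\in\R^g$. The potentials
\[
p_\theta(x)=U(\theta+x\omega),\qquad\theta\in\T^g,
\]
form the isospectral torus of $\sE$, and $p_{\theta+t\omega'}$ solves \eqref{KdV}, see \cite{DMN,GH}. For $g\ge2$ these solutions are in general only quasi-periodic in $x$.

The stability problem for cnoidal waves goes back to Benjamin \cite{Be}. Perturbations of the same period were treated by McKean \cite{McK} and by Angulo, Bona and Scialom \cite{ABS}. Deconinck and Kapitula \cite{DK} allowed any multiple of the period, and Nivala and Deconinck \cite{ND} studied periodic finite-gap solutions in that setting. For perturbations which are \emph{localised} on the line, spectral stability of cnoidal waves is due to Bottman and Deconinck \cite{BD}, and linear stability in a space-modulated sense to Rodrigues \cite{Ro}. Mikikits-Leitner and Teschl \cite{MT} found the long time asymptotics of a fixed, rapidly decaying perturbation of a finite-gap solution. The limiting phase depends on the ray $x/t$, so one cannot expect to stay close to a single translate of the wave. Laurens \cite{La} proved global well-posedness for $H^{-1}(\R)$ perturbations of smooth periodic solutions. For a different Hamiltonian equation, the complex Klein-Gordon equation, plane waves were shown to be stable against localised perturbations in \cite{BGR}.

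To our knowledge, nonlinear stability against localised perturbations has remained open for \eqref{KdV}. The usual Lyapunov argument fails because a slow modulation of the phase costs almost no energy but is large in $L^2(\R)$. Koch and Liao \cite{KL} met the same degeneracy for the circle of constant solutions of the Gross-Pitaevskii equation. They measured distances by choosing the best phase separately near each point, and they obtained conserved energies from a renormalised transmission coefficient. We carry these two ideas over to the isospectral torus.

Let $I_n=(n-1,n+1)$. For an integer $s$ we write $\|f\|_{s,n}=\|f\|_{H^s(I_n)}$ and $\|f\|_{s,\infty}=\sup_n\|f\|_{s,n}$, where $H^s(I)$ is the dual of $H_0^{-s}(I)$ if $s<0$. Then $\sum_n\|f\|_{s,n}^2\approx\|f\|_{H^s(\R)}^2$. The distance of $q$ to the torus is
\begin{equation}\label{Ds}
D_s(q)=\Bigl(\sum_{n\in\Z}d_{s,n}(q)^2\Bigr)^{1/2},\qquad d_{s,n}(q)=\min_{\theta\in\T^g}\|q-p_\theta\|_{s,n}.
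\end{equation}
Clearly $|D_s(q+v)-D_s(q)|\lesssim\|v\|_{H^s}$ and $D_s(p_\theta)=0$.

All potentials in this paper are real. For $v_0$ in the Schwartz class $\cS$, equation \eqref{KdV} has a unique global solution $q(t)=p_{\theta+t\omega'}+v(t)$ with $v(0)=v_0$ and $v\in C^1(\R;\cS)$, see \cite{EGT}. We call these solutions classical.

\begin{thm}\label{thm:stab}
Let $s\ge-1$ be an integer and $M>0$. There is $C=C(\sE,s,M)$ such that every classical solution with $D_s(q(0))\le M$ satisfies
\begin{equation}\label{stab}
C^{-1}D_s(q(0))\le D_s(q(t))\le CD_s(q(0))\qquad\hbox{for all }t\in\R .
\end{equation}
In particular, if $q(0)=p_\theta+v_0$ and $\|v_0\|_{H^s}\le M$, there are smooth phases $\vartheta(t,\cdot):\R\to\R^g$ such that for every $k\geq0$
\begin{equation}\label{mod}
\sup_{t\in\R}\Bigl(\bigl\|q(t,x)-U(\vartheta(t,x)+x\omega)\bigr\|_{H^s_x}+\|\d_x\vartheta(t)\|_{H^k}\Bigr)\le C(\sE,s,k,M)\|v_0\|_{H^s}.
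\end{equation}
\end{thm}

For a cnoidal wave $\phi(x-ct)$ this says that $q(t)$ stays $H^s(\R)$-close to $\phi(x-ct+\psi(t,x))$, with $\d_x\psi$ small in every $H^k(\R)$. The estimate passes to rough solutions, and to data whose phase is modulated from the start.

\begin{cor}\label{cor}
\begin{enumerate}
\item Let $q(t)$ be, for each $t$, the distributional limit of classical solutions whose data $p_\theta+v_{0,j}$ satisfy $v_{0,j}\to v_0$ in $H^s$. Then \eqref{mod} and the upper bound in \eqref{stab} hold. If $p_\theta$ is periodic, this covers the solutions of \cite{La} for all $v_0\in H^s(\R)$, $s\ge-1$.
\item Let $s\ge1$. Every $q_0\in H^s_{\rm loc}$ with $D_s(q_0)\le M$ is the initial value of a global continuous distributional solution with $\sup_tD_s(q(t))\le CD_s(q_0)$.
\end{enumerate}
\end{cor}

The Lax operator of \eqref{KdV} is $L_q=-\d_x^2+q$. For $q\in p_\theta+C_c^\infty$ its spectrum consists of $\sE$ and finitely many simple eigenvalues $\lambda_j\notin\sE$. Let $a(z)$ be the reciprocal of the transmission coefficient relative to $p_\theta$. Then $|a|\ge1$ on $\sE$, and we put
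\[
\Sigma_s(q)=\sum_j\dist(\lambda_j,\sE)^{3/2}+\int_\sE\ln|a(\lambda+i0)|\,\dist(\lambda,\R\setminus\sE)^{1/2}(1+|\lambda|)^s\,d\lambda .
\]
Our conserved energies are comparable to $\Sigma_s$. Behind Theorem \ref{thm:stab} is therefore the following nonlinear Plancherel inequality.

\begin{thm}\label{thm:spec}
Let $s\ge-1$ be an integer and $q\in p_\theta+C_c^\infty$. If $\Sigma_s(q)\le M$ or $D_s(q)\le M$, then
\[
C^{-1}D_s(q)^2\le\Sigma_s(q)\le CD_s(q)^2,\qquad C=C(\sE,s,M).
\]
\end{thm}

\begin{rmk}
\begin{enumerate}
\item On the zero background, low regularity conserved energies are due to Koch and Tataru \cite{KT} and to Killip, Vi\c san and Zhang \cite{KVZ}. Our use of the diagonal Green's function follows Killip and Vi\c san \cite{KV}.
\item Theorem \ref{thm:spec} belongs to the theory of sum rules. See Killip and Simon \cite{KS} for the zero background and Killip \cite{Ki} for $L^2$ perturbations of periodic potentials. The closest results are those of Damanik, Killip and Simon \cite{DKS} and of Yuditskii \cite{Yu}. They characterise spectrally the Jacobi matrices whose local distances to a periodic, respectively finite-gap, torus are square summable. Their proofs rest on an algebraic ``magic formula''. We use instead the elementary inequality $|\nabla f|^2\lesssim f$ for nonnegative functions with bounded second derivative, often named after Glaeser.
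\item We treat only integer $s$, and our constants are not claimed to be uniform in $\sE$. Uniqueness is not asserted in Corollary \ref{cor}(2).
\end{enumerate}
\end{rmk}

The rest of the paper is arranged in this way.
\begin{itemize}
\item Section \ref{sec:G} collects what we need about the Green's function and the torus.
\item In Section \ref{sec:T} we construct, for $\inf\sigma(L_q)>-b$, conserved energies $\cE_s\approx\Sigma_s$ (Theorem \ref{thm:E}).
\item Section \ref{sec:low} shows $D_s^2\lesssim\cE_s$ (Theorem \ref{thm:low}).
\item Section \ref{sec:up} shows $\cE_s\lesssim D_s^2$ (Theorem \ref{thm:up}).
\end{itemize}
We close the introduction by deducing the main results from these three theorems.

\begin{proof}[Proof of Theorem \ref{thm:spec}]
If $\Sigma_s(q)\le M$, then $\inf\sigma(L_q)\ge E_0-M^{2/3}$. Theorems \ref{thm:E} and \ref{thm:low}, with $b=2-E_0+M^{2/3}$, give $D_s^2\lesssim\Sigma_s$. If $D_s(q)\le M$, Theorems \ref{thm:E} and \ref{thm:up} give $\Sigma_s\lesssim D_s^2$. So each hypothesis implies the other with a larger $M$, and both inequalities hold.
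\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Theorems \ref{thm:low} and \ref{thm:up} extend by density to $p_\theta+\cS$. Take $b$ from Theorem \ref{thm:up}. By Theorem \ref{thm:E}, for all $t$,
\[
\inf\sigma(L_{q(t)})\ge2-b,\qquad\cE_s(q(t))=\cE_s(q(0))\lesssim D_s(q(0))^2 .
\]
Theorem \ref{thm:low} gives the upper bound in \eqref{stab}. The lower bound follows by exchanging the times $0$ and $t$, and \eqref{mod} follows from Lemma \ref{lem:torus}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $\T^g$ is compact, each $d_{s,n}$ is lower semicontinuous under distributional convergence. By Fatou's lemma so is $D_s$. This gives (1); for periodic $p_\theta$ the theorem of \cite{La} says that $v_0\mapsto v(t)$ extends continuously to $H^{-1}(\R)$.

For (2), write $q_0=U(\vartheta+x\omega)+v$ as in Lemma \ref{lem:torus}(2). Choose $v_j\in C_c^\infty$ with $v_j\to v$ in $H^s$. Choose $\vartheta_j\in C_c^\infty$ with $\vartheta_j=\vartheta$ on $[-j,j]$ and $\vartheta_j'\to\vartheta'$ in $H^s$: one cuts off $\vartheta'$ and then returns to $0$ slowly enough. The data $U(\vartheta_j+x\omega)+v_j$ lie in $p_0+C_c^\infty$. By Lemma \ref{lem:torus}(3) and Theorem \ref{thm:stab} their solutions satisfy $\limsup_j\sup_tD_s(q_j(t))\lesssim D_s(q_0)$. Hence $\|q_j\|_{1,\infty}$ and $\|\d_tq_j\|_{-2,\infty}$ are bounded, and a subsequence converges locally uniformly to the required solution.
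\end{proof}

\section{The Green's function and the torus}\label{sec:G}

We fix $b>1-E_0$ and put $J=[-b-2,-b-1]$. We write $L_q>c$ for $\inf\sigma(L_q)>c$. A prime denotes $\d_x$, and a dot denotes the derivative in a parameter $\tau$. We also fix a partition of unity $\chi_n=\chi_0(\cdot-n)\in C_c^\infty(I_n)$.

\subsection{The diagonal Green's function}
Let $q$ be smooth with all derivatives bounded, and $z\notin\sigma(L_q)$. Let $\psi_\pm$ solve $L_q\psi=z\psi$ and decay at $\pm\infty$, and put $m_\pm=\psi_\pm'/\psi_\pm$, so that $m_\pm'+m_\pm^2=q-z$. The diagonal $G=G(x,z;q)$ of the kernel of $(L_q-z)^{-1}$ satisfies $1/G=m_--m_+$ and $G'/G=m_-+m_+$. For $z$ below the spectrum we have
\begin{gather}
-2GG''+(G')^2+4(q-z)G^2=1,\label{quad}\\
\d_\tau\frac1{2G}=G\dot q-\frac12\d_x\Bigl(G\,\d_\tau\frac{G'}G\Bigr),\label{var}\\
\d_t\frac1{2G}=\d_x\frac{q+2z}{G}\qquad\hbox{if $q$ solves \eqref{KdV}}.\label{micro}
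\end{gather}
Here \eqref{quad} follows from the two Riccati equations, and \eqref{var} from the sum of the identities $(G\dot m_\pm)'=G\dot q\pm\dot m_\pm$. Identity \eqref{micro} follows from the Lax evolution $\d_t\psi=2(q+2z)\psi'-q'\psi$.

We recall the classical expansions as $z=-\kappa^2\to-\infty$, see \cite[Chapter 1]{GH}:
\begin{equation}\label{exp}
m_\mp\sim\pm\kappa+\sum_{j\ge1}(\pm\kappa)^{-j}\mathfrak m_j[q],\qquad 2\kappa G\sim1+\sum_{j\ge0}\mathfrak r_j[q]\,z^{-j-1}.
\end{equation}
The coefficients are differential polynomials, the $\mathfrak m_{2j}$ are total derivatives, and \eqref{quad}--\eqref{micro} hold term by term. Moreover $\mathfrak r_j$ is a nonzero multiple of the variational derivative of the $j$-th conserved quantity $\int h_j\,dx$. Here $h_0=q^2$, $h_1=(q')^2+2q^3$, and
\begin{equation}\label{hj}
h_j=(\d_x^jq)^2+\hbox{monomials in $q,\dots,\d_x^{j-1}q$ with at most $2j-2$ derivatives}.
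\end{equation}

The next lemma says that $G$ depends almost locally on $q$.

\begin{lem}\label{lem:G}
Let $L_q,L_{\tilde q}>-b$ and $\|q\|_{-1,\infty},\|\tilde q\|_{-1,\infty}\le M$. Then for $z\in J$
\begin{equation}\label{loc}
\|G(z;q)-G(z;\tilde q)\|_{1,n}\le C(b,M)\sum_me^{-|n-m|}\|q-\tilde q\|_{-1,m},
\end{equation}
and $\|G(z;q)\|_{1,\infty}\le C(b,M)$.
\end{lem}

\begin{proof}
Since $|\int qf^2|\lesssim M\sum_n\|\chi_nf^2\|_{H^1}$, the Gagliardo-Nirenberg inequality gives
\begin{equation}\label{form}
\Bigl|\int qf^2\,dx\Bigr|\le\tfrac12\|f'\|_{L^2}^2+C(M)\|f\|_{L^2}^2 .
\end{equation}
Together with $L_q-z\ge1$ this yields $L_q-z\gtrsim1-\d_x^2$. Conjugation by $e^{\varphi}$ with $|\varphi'|\le\frac12$ lowers the real part of the quadratic form by at most $\frac14\|f\|_{L^2}^2$. So the resolvent $\mathcal R=(L_q-z)^{-1}$, cut off near $I_n$ on one side and near $I_m$ on the other, maps $H^{-1}$ to $H^1$ with norm $\lesssim e^{-|n-m|/2}$.

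By Plancherel's theorem, multiplication by $u$ is a Hilbert-Schmidt operator $H^1\to H^{-1}$ of norm $\lesssim\|u\|_{H^{-1}}$. If $u$ and $\dot q$ are supported near $I_n$ and $I_m$, it follows that
\[
\Bigl|\int u\,\d_\tau G\,dx\Bigr|=|\operatorname{tr}(u\mathcal R\dot q\mathcal R)|\lesssim e^{-|n-m|}\|u\|_{H^{-1}}\|\dot q\|_{H^{-1}} .
\]
The hypotheses hold on the segment from $q$ to $\tilde q$, so \eqref{loc} follows by duality and the partition of unity. For the last claim take $\tilde q=1-b$.
\end{proof}

\subsection{The isospectral torus}
Let $\Gamma_k=(E_{2k-1},E_{2k})$, $1\le k\le g$, be the gaps. Put
\[
R(z)=\prod_{i=0}^{2g}(E_i-z),\qquad y=\sqrt R ,
\]
with $y$ holomorphic on $\C\setminus\sE$ and positive on $(-\infty,E_0)$. On $\sE$ we always take boundary values from above. With $E_{2g+1}=\infty$,
\begin{equation}\label{sign}
y=(-1)^k|y|\ \hbox{ on }\Gamma_k,\qquad y=-i(-1)^k|y|\ \hbox{ on }(E_{2k},E_{2k+1}).
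\end{equation}
We use the following facts from finite-gap theory \cite{DMN,GH}. The spectrum of $L_{p_\theta}$ is $\sE$, and
\begin{equation}\label{A}
G(x,z;p_\theta)=\frac{A(x,z)}{2y(z)},\qquad A(x,z)=\prod_{k=1}^g(\mu_k-z),\qquad\mu_k=\mu_k(\theta+x\omega)\in\overline{\Gamma_k}.
\end{equation}
With $\nu_k=\frac12A'(x,z)|_{z=\mu_k}$, the map $\theta+x\omega\mapsto(\mu_k,\nu_k)_{k=1}^g$ is a diffeomorphism from $\T^g$ onto the product of the ovals $\{\nu^2=R(\mu),\ \mu\in\overline{\Gamma_k}\}$.

\begin{lem}\label{lem:torus}
Let $s\ge-1$, and let $\theta_n$ realise the minimum $d_{s,n}=d_{s,n}(q)$.
\begin{enumerate}
\item $|\theta_n-\theta_{n+1}|\lesssim d_{s,n}+d_{s,n+1}$, and $\|q-p_{\theta_n}\|_{s,m}\lesssim\sum_ld_{s,l}$, where $l$ runs from $\min(m,n)$ to $\max(m,n)$.
\item If $D_s(q)<\infty$, then $q=U(\vartheta+x\omega)+v$ with $\|v\|_{H^s}+\|\vartheta'\|_{H^k}\lesssim_kD_s(q)$ for all $k$.
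\item If $s\ge1$ and $\|\vartheta'\|_{H^s}\le M$, then $D_s(U(\vartheta+x\omega)+v)\lesssim_M\|\vartheta'\|_{H^s}+\|v\|_{H^s}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{exp} and \eqref{A} the coefficients of $A$ are differential polynomials in $p_\theta$. Hence $\theta\mapsto p_\theta|_{(0,1)}$ is an injective immersion of $\T^g$ into $H^s(0,1)$. By compactness and translation,
\[
|\theta-\tilde\theta|\approx\|p_\theta-p_{\tilde\theta}\|_{H^s(n,n+1)}\quad\hbox{uniformly in }n.
\]
This gives (1). For (2), lift the $\theta_n$ to $\R^g$ with minimal increments and put $\vartheta=\sum\chi_n\theta_n$. For (3), compare with $p_{\vartheta(n)}$ on $I_n$.
\end{proof}

\section{The transmission coefficient and the energies}\label{sec:T}

\subsection{The transmission coefficient}
Let $p=p_\theta$ and $q\in p+C_c^\infty$. Normalise $\psi_\pm$ to agree near $\pm\infty$ with the corresponding solutions $\psi^p_\pm$ for $p$. We define $a$ as the quotient of Wronskians
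\[
a(z)=W(\psi_+,\psi_-)/W(\psi_+^p,\psi_-^p).
\]
It is holomorphic on $\C\setminus\sE$, its zeros are simple and are the eigenvalues $\lambda_j$, and variation of constants gives
\begin{equation}\label{dloga}
\d_\tau\ln a=\int G\dot q\,dx .
\end{equation}
By \eqref{var}, applied along the segment from $p$ to $q$, we get for $z$ below the spectrum
\begin{equation}\label{loga}
\ln a(z)=\int\Bigl(\frac1{2G(x,z;q)}-\frac1{2G(x,z;p)}\Bigr)dx .
\end{equation}

Since $m_\pm^p=(\frac12A'\mp y)/A$ and $q-p$ has compact support, $a$ is meromorphic on the affine curve $y^2=R$. So there are finitely many eigenvalues, and $\ln a$ has at most logarithmic singularities on $\R$. In the interior of $\sE$ we may take $\psi_+^p=\overline{\psi_-^p}$. To the right of the support, $\psi_-=a\psi_-^p+\beta\psi_+^p$ for some $\beta$. As $W(\psi_-,\overline{\psi_-})$ is constant, $|a|^2=1+|\beta|^2\ge1$.

We also need $\ln a$ for large complex $z$. Let $q=p$ outside a compact subset of $(x_1,x_2)$. The function $m_-^p(x_1)$ is meromorphic in $1/\kappa$ near $0$. Gronwall's inequality for the Riccati equation then shows that the expansion \eqref{exp} of $m_-$ holds on $[x_1,x_2]$ uniformly for $\Re\kappa\ge0$. From
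\[
a=\exp\Bigl(\int_{x_1}^{x_2}(m_--m_-^p)\,dx\Bigr)\,\frac{m_--m_+^p}{m_-^p-m_+^p}\Big|_{x=x_2}
\]
we obtain, uniformly for $\Re\kappa\ge0$,
\begin{equation}\label{aexp}
\ln a\sim\sum_{j\ \mathrm{odd}}\kappa^{-j}\int(\mathfrak m_j[q]-\mathfrak m_j[p])\,dx .
\end{equation}

\subsection{The renormalisation}
Both \eqref{loga} and the coefficients in \eqref{aexp} contain terms linear in $q-p$, which $D_s(q)$ does not control. We combine them so that these terms cancel.

A \emph{weight} is a real rational function $\rho$ whose finite poles are simple and lie in $J$. Let $h$ be a function on $(-\infty,-b)$ with an asymptotic expansion at $-\infty$ in integer powers of $z$. We set
\[
\Lambda_\rho[h]=\sum_{\zeta\in J}h(\zeta)\Res_\zeta\rho-\bigl(\hbox{coefficient of $z^{-1}$ in the expansion of }\rho h\bigr).
\]
If $h$ is rational and has no poles in $(-\infty,-b)$, the residue theorem gives
\begin{equation}\label{res}
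\Lambda_\rho[h]=-\sum_{\mu\ \mathrm{finite\ pole\ of}\ h}\Res_\mu(\rho h).
\end{equation}
For $L_q>-b$ define
\[
\fe_\rho(q)=\Lambda_\rho\Bigl[\frac y{2G}\Bigr],\qquad N_\rho(q)=\Lambda_\rho[yG],
\]
and, if in addition $q\in p+\cS$,
\begin{equation}\label{Edef}
\cE_\rho(q)=\int\bigl(\fe_\rho(q)-\fe_\rho(p)\bigr)dx .
\end{equation}
By \eqref{var}, $N_\rho$ is the gradient of $\cE_\rho$. By \eqref{A} and \eqref{res} it vanishes on the whole torus:
\begin{equation}\label{grad}
\d_\tau\cE_\rho(q)=\int N_\rho(q)\dot q\,dx,\qquad N_\rho(p_\theta)=0\quad\hbox{for all }\theta .
\end{equation}

\subsection{Trace formula}
Fix $\phi_k\in C_c^\infty(\Gamma_k)$ with $\int\phi_k=1$. Let $\xi=\frac1\pi\Im\ln a(\lambda+i0)$ be the spectral shift function, and put
\[
\pi_k(\rho)=\int_{\Gamma_k}\rho y\,d\lambda,\qquad n_k(q)=\int\phi_k\xi\,d\lambda .
\]
Let $F_\rho(\lambda)=\int_{E_0}^\lambda\rho y$ on $[-b,E_0]$, and $F_\rho(\lambda)=\int_{E_{2k-1}}^\lambda(\rho y-\pi_k(\rho)\phi_k)$ on $\Gamma_k$. Then $|F_\rho(\lambda)|\lesssim\dist(\lambda,\sE)^{3/2}$.

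\begin{prop}\label{prop:trace}
Let $q\in p+C_c^\infty$ and $L_q>-b$. Then
\begin{equation}\label{trace}
\cE_\rho(q)=\frac1\pi\int_\sE\rho\,\Im y\,\ln|a|\,d\lambda+\sum_jF_\rho(\lambda_j)+\sum_{k=1}^g\pi_k(\rho)n_k(q).
\end{equation}
If $\dot q=u\in C_c^\infty$ and $\varphi_j$ are the normalised eigenfunctions, then
\begin{equation}\label{dn}
\d_\tau n_k(q)=\sum_j\phi_k(\lambda_j)\int u\varphi_j^2\,dx .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{loga} and \eqref{aexp}, $\cE_\rho(q)=\Lambda_\rho[y\ln a]$. Apply the residue theorem to $\rho y\ln a$ on a large disc slit along $[-b,\infty)$. By \eqref{aexp} the circle contributes, in the limit, the coefficient of $z^{-1}$. Therefore
\[
\cE_\rho(q)=\frac1\pi\int_{-b}^\infty\rho\,\Im(y\ln a)\,d\lambda
=\frac1\pi\int_\sE\rho\,\Im y\,\ln|a|\,d\lambda+\int_{[-b,\infty)\setminus\sE}\rho y\,\xi\,d\lambda .
\]
Off $\sE$ the function $\xi$ is piecewise constant, vanishes near $-b$, and jumps by $-1$ at each $\lambda_j$. Integration by parts gives \eqref{trace}.

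Formula \eqref{dn} is the familiar spectral averaging formula. To get it, integrate \eqref{dloga} in $\tau$ at $z=\lambda+i\eta$, test the imaginary part against $\phi_k$, and let $\eta\to0$.
\end{proof}

\subsection{The energies}
Fix distinct points $z_0,\dots,z_{2g}\in J$. The function
\[
W_s(z)=(z+b+3)^{s+1}\prod_{j=0}^{2g}(z-z_j)^{-1}
\]
is positive on $[-b,\infty)$. There is a unique real polynomial $P_s=(-z)^g+\dots$ with
\begin{equation}\label{period}
\int_{\Gamma_k}P_sW_s\,y\,d\lambda=0,\qquad k=1,\dots,g .
\end{equation}
Indeed, a solution of the homogeneous linear system has degree less than $g$ and a zero in each gap, so it vanishes. Likewise $P_s$ has exactly one simple zero in each open gap, and no others. We put
\[
\rho_s=-P_sW_s,\qquad\cE_s=\cE_{\rho_s},\qquad N_s=N_{\rho_s},\qquad\fe_s=\fe_{\rho_s}.
\]

\begin{thm}\label{thm:E}
Let $s\ge-1$. The energy $\cE_s$ is continuous on $\{q\in p_\theta+\cS:L_q>-b\}$. Both $\cE_s$ and $\inf\sigma(L_q)$ are constant along classical solutions. If $q\in p_\theta+C_c^\infty$ and $L_q>-b$, then $\cE_s(q)\approx\Sigma_s(q)$, with constants depending only on $\sE,s,b$. In particular
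\begin{equation}\label{mono}
0\le\cE_{-1}\lesssim\cE_0\lesssim\cE_1\lesssim\cdots .
\end{equation}
\end{thm}

\begin{proof}
Continuity follows from \eqref{grad}. The Lax equation shows that the spectrum is conserved. By \eqref{micro}, $\d_t\fe_s(q)=\d_x\Lambda_{\rho_s}[y(q+2z)/G]$, and the same holds for the background. The difference of the two fluxes vanishes at $\pm\infty$, so $\cE_s$ is conserved.

By \eqref{period} the last sum in \eqref{trace} is absent. The sign of $P_s$ on $[E_{2k},E_{2k+1}]$ is $(-1)^k$. By \eqref{sign} we thus have on $\sE$
\[
\rho_s\Im y=|\rho_sy|\approx\dist(\lambda,\R\setminus\sE)^{1/2}(1+|\lambda|)^s .
\]
On $[-b,E_0)$ we have $\rho_sy<0$. In each gap $\rho_sy$ is first positive and then negative, with integral zero, and it vanishes like a square root at both ends. Hence $F_{\rho_s}(\lambda)\approx\dist(\lambda,\sE)^{3/2}$.
\end{proof}

\begin{lem}\label{lem:N}
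There are real constants $\alpha_j$ and $c_s\ne0$ such that
\begin{equation}\label{Nform}
N_{-1}(q)=\frac12+\sum_{j=0}^{2g}\alpha_jG(z_j;q),\qquad N_s(q)=c_s\d_x^{2s}q+\tilde N_s(q)\quad(s\ge0),
\end{equation}
and the following holds. If $L_q,L_{\tilde q}>-b$, and $q,\tilde q$ are bounded by $M$ in the norm $\|\cdot\|_{\max(s-1,-1),\infty}$, then
\begin{align}
\|\tilde N_s(q)-\tilde N_s(\tilde q)\|_{-s,n}&\lesssim_M\sum_me^{-|n-m|}\|q-\tilde q\|_{s-1,m}&&(s\ge0),\label{Nt}\\
\|N_s(q)-N_s(\tilde q)\|_{-s,n}&\lesssim_M\sum_me^{-|n-m|}\|q-\tilde q\|_{s,m}&&(s\ge-1).\label{N}
\end{align}
\end{lem}

\begin{proof}
The function $\rho_sy/\kappa$ is meromorphic at infinity with leading term $-z^s$. By \eqref{exp}, $N_s$ is a linear combination of $1$, the $G(z_j)$ and $\mathfrak r_0,\dots,\mathfrak r_s$, in which $\mathfrak r_s$ has coefficient $\frac12$. For $s=-1$ the constant is $\frac12$. This gives \eqref{Nform}.

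Lemma \ref{lem:G} handles the $G(z_j)$. Test the remaining part of $\tilde N_s(q)-\tilde N_s(\tilde q)$ against $u\in H_0^s(I_n)$. By \eqref{hj} we obtain integrals of products in which no factor has more than $s-1$ derivatives. The factor containing $u$ is estimated in $L^\infty$. At most two other factors have $s-1$ derivatives; we estimate these in $L^2$ and the rest in $L^\infty$. This proves \eqref{Nt}, and \eqref{N} follows.
\end{proof}

\section{The lower bound for the energies}\label{sec:low}

\begin{thm}\label{thm:low}
Let $s\ge-1$, $q\in p_\theta+C_c^\infty$, $L_q>1-b$ and $\cE_s(q)\le M$. Then
\[
D_s(q)^2\le C(\sE,s,b,M)\,\cE_s(q).
\]
\end{thm}

Positivity of the energy will control the gradients $N_\rho(q)$. These measure how far $2yG$ is from a polynomial in $z$, and we show that this in turn measures the distance to the torus. Implicit constants in this section depend on $\sE,s,b,M$.

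\subsection{Consequences of positivity}

\begin{lem}\label{lem:ul}
Under the hypotheses of Theorem \ref{thm:low}, $\|q\|_{-1,\infty}\lesssim1$.
\end{lem}

\begin{proof}
Let $w=m_-(\cdot,1-b)$, so that $q=1-b+w'+w^2$. For $\chi=\chi_n$ and $0\le\tau\le1$ put
\[
w_\tau=(1-\tau\chi)w,\qquad q_\tau=1-b+w_\tau'+w_\tau^2 .
\]
Then $q_\tau\in p_\theta+C_c^\infty$. The function $\exp\int w_\tau$ is a positive solution at energy $1-b$, so $L_{q_\tau}\ge1-b$. For $z\in J$, Sturm comparison gives $m_+\le w_\tau\le m_-$, where $m_\pm$ now belong to $q_\tau$ and $z$. Therefore
\[
|G'-2w_\tau G|=\frac{|(m_--w_\tau)-(w_\tau-m_+)|}{(m_--w_\tau)+(w_\tau-m_+)}\le1 .
\]
We have $\dot q_\tau=-(\chi w)'-2\chi ww_\tau$. With $N=N_{-1}(q_\tau)$, \eqref{grad} and \eqref{Nform} give
\[
\d_\tau\cE_{-1}(q_\tau)=\int\chi w\,(N'-2w_\tau N)\,dx\le-(1-\tau)\int\chi w^2dx+\sum_j|\alpha_j|\int\chi|w|\,dx .
\]
We integrate in $\tau$ and use $\cE_{-1}(q_1)\ge0$ and \eqref{mono}. The result is $\int\chi_nw^2\lesssim1$ for all $n$. Since $L^1(I_n)\subset H^{-1}(I_n)$, the claim follows.
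\end{proof}

\begin{lem}\label{lem:gl}
Assume in addition that $\|q\|_{\max(s-1,-1),\infty}\lesssim1$. Then $\|N_s(q)\|_{H^{-s}}^2\lesssim\cE_s(q)$. Moreover there is $\tau_0\gtrsim1$ such that
\begin{equation}\label{near}
\cE_s(q+\tau u)\lesssim\cE_s(q)+\tau^2\quad\hbox{for }u\in C_c^\infty,\ \|u\|_{H^s}=1,\ |\tau|\le\tau_0\le1 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{form} and $L_q+b\ge1$ we have $L_q+b\gtrsim1-\d_x^2$. Hence $L_{q+\tau u}>-b$ for $|\tau|\le\tau_0$. By \eqref{mono}, \eqref{grad} and \eqref{N},
\[
0\le\cE_s(q+\tau u)\le\cE_s(q)+\tau\int N_s(q)u\,dx+C\tau^2 .
\]
Take $\tau=\pm\tau_0(\cE_s(q)/M)^{1/2}$, or let $\tau\to0$ if $\cE_s(q)=0$. This bounds $N_s(q)$, and then \eqref{near} follows from the same inequality.
\end{proof}

Let $B(x,z)=(-z)^g+\dots$ be the polynomial in $z$ which agrees with $2yG(x,z;q)$ at $z_1,\dots,z_g$, and put
\[
r(x,z)=2y(z)G(x,z;q)-B(x,z).
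\]

\begin{lem}\label{lem:r}
We have $\sup_{\zeta\in J}\|r(\cdot,\zeta)\|_{H^1}^2\lesssim\cE_{-1}(q)$.
\end{lem}

\begin{proof}
Let $\Pi(z)=\prod_{k=1}^g(z-z_k)$. For $\zeta\in J$ with $\Pi(\zeta)\neq0$ consider the weight
\[
\rho(z)=\frac{\Pi(\zeta)}{(z-\zeta)\Pi(z)} .
\]
Its residues are bounded and $|\rho(\lambda)|\lesssim(1+|\lambda|)^{-g-1}$ on $[-b,\infty)$, uniformly in $\zeta$. We have $\Lambda_\rho[B]=0$, $r(z_k)=0$ for $1\le k\le g$, and $\rho r=O(z^{-2})$. Hence $2N_\rho(q)=r(\cdot,\zeta)$.

Let $u\in C_c^\infty$, $\|u\|_{H^{-1}}=1$, $|\tau|\le\tau_0$ and $q_\tau=q+\tau u$. The first two terms of \eqref{trace} for $\cE_\rho(q_\tau)$ are $O(\Sigma_{-1}(q_\tau))$. In \eqref{dn} there are $O(\Sigma_{-1}(q_\tau))$ nonzero terms, because $\phi_k$ is supported away from $\sE$. Each of them is $O(\|\varphi_j\|_{H^1}^2)=O(1)$ by \eqref{form}. Theorem \ref{thm:E} and \eqref{near} with $s=-1$ now give
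\[
|\cE_\rho(q_\tau)-\cE_\rho(q)|\lesssim\cE_{-1}(q)+\tau^2 .
\]
On the other hand, Lemma \ref{lem:G} gives $\cE_\rho(q_\tau)-\cE_\rho(q)=\tau\int N_\rho(q)u\,dx+O(\tau^2)$. We choose $\tau$ as in the previous proof.
\end{proof}

\subsection{Local rigidity}
The polynomial coordinates in the next proof are those of Jacobi and Mumford \cite{Mu}.

\begin{lem}\label{lem:rig}
Let $\varepsilon_n^2=\int_J\|r(\cdot,z)\|_{1,n}^2dz$. Then $d_{-1,n}(q)\lesssim\varepsilon_n$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:ul} we may assume that $\varepsilon=\varepsilon_n$ is small. All norms are taken on $I_n$, and polynomials in $z$ are identified with their coefficients. By Lemma \ref{lem:G}, $B$ is bounded in $H^1$.

\smallskip\noindent\textbf{Step 1. An approximate polynomial identity.}
Put
\[
\Delta=-2BB''+(B')^2+4(q-z)B^2-4R ,
\]
a polynomial of degree at most $2g$. By \eqref{quad} the same expression vanishes when $B$ is replaced by $\tilde A=2yG=B+r$. So for $z\in J$
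\[
\Delta=2r\tilde A''+2Br''-r'(\tilde A'+B')-4(q-z)r(\tilde A+B).
\]
We have $H^1\cdot H^{-1}\subset H^{-1}$ and $L^1\subset H^{-1}$. Since all norms on polynomials of degree at most $2g$ are equivalent, the coefficients of $\Delta$ are $O(\varepsilon)$ in $H^{-1}$.

Write $B=(-z)^g+B_1(-z)^{g-1}+\dots$ and $Q(B)=\sum_iE_i-2B_1$. The coefficient of $z^{2g}$ in $\Delta$ is $4(q-Q(B))$. Therefore
\begin{equation}\label{qQ}
\|q-Q(B)\|_{H^{-1}}\lesssim\varepsilon .
\end{equation}

\smallskip\noindent\textbf{Step 2. An ordinary differential equation.}
For a real polynomial $Y$ of degree less than $g$, division with remainder gives
\[
Y^2+4(Q(B)-z)B^2-4R=2B\,H(B,Y)+K(B,Y),\qquad\deg H,\ \deg K<g .
\]
The maps $H$ and $K$ are polynomial, and at most quadratic in $Y$. Consider in $\R^{2g}$ the system
\begin{equation}\label{ode}
B'=Y,\qquad Y'=H(B,Y).
\end{equation}
Along its solutions $K=-2BB''+(B')^2+4(Q(B)-z)B^2-4R$. So $K'$ is divisible by $B$, and having smaller degree it vanishes. Thus $K$ is a first integral. By \eqref{quad} and \eqref{A}, each $p_\theta$ gives a solution $(A,A')$ with $K=0$ and $p_\theta=Q(A)$. These solutions fill a compact set $\mathcal M\subset\R^{2g}$.

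We return to the polynomial $B$ built from $q$. By Step 1,
\[
2B\bigl(H(B,B')-B''\bigr)+K(B,B')=\Delta-4(q-Q(B))B^2=O(\varepsilon)\quad\hbox{in }H^{-1}.
\]
Division by $B$ is a linear map whose coefficients are polynomial in $B$, hence bounded in $H^1$. It follows that
\[
B''=H(B,B')+h',\qquad\|h\|_{L^2}+\|K(B,B')\|_{H^{-1}}\lesssim\varepsilon .
\]
Let $Y=B'-h$ and $X=(B,Y)$. Then $Y$ is bounded in $L^2$ and $Y'=H(B,B')$ is bounded in $L^1$, so $X$ is uniformly bounded. It solves \eqref{ode} with an error $O(\varepsilon)$ in $L^1$. Hence $K(X)$ has oscillation $O(\varepsilon)$ on $I_n$. It also differs from $K(B,B')$ by $O(\varepsilon)$ in $L^1$. Testing against $\chi_n$ we conclude
\begin{equation}\label{Ksmall}
|K(X(n))|\lesssim\varepsilon .
\end{equation}

\smallskip\noindent\textbf{Step 3. The point $X(n)$ is near $\mathcal M$.}
The zero set of $K$ is larger than $\mathcal M$, and here we use selfadjointness. We claim that $\dist(X(n),\mathcal M)\to0$ as $\varepsilon\to0$, uniformly in $q$ and $n$.

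The function $G(n,\cdot)$ is the Stieltjes transform of a positive measure on $[-b,\infty)$, and it is bounded at $z_1$. These functions form a normal family on $\C\setminus[-b,\infty)$. Along any sequence with $\varepsilon\to0$ we may thus assume that $G(n,\cdot)\to G_*$ and $X(n)\to(B_*,Y_*)$. Since $\|r(n,\cdot)\|_{L^2(J)}\lesssim\varepsilon$, we have $G_*=B_*/(2y)$ on $J$, and hence in the upper half plane. There $\Im G_*\ge0$. By \eqref{sign}, $(-1)^kB_*\ge0$ on $(E_{2k},E_{2k+1})$, so $B_*$ has a zero $\mu_k$ in each $\overline{\Gamma_k}$. By \eqref{Ksmall}, $Y_*(\mu_k)^2=4R(\mu_k)$. The description of the torus after \eqref{A} shows that $(B_*,Y_*)\in\mathcal M$, which proves the claim.

\smallskip\noindent\textbf{Step 4. Conclusion.}
Near $\mathcal M$ the zeros $\mu_k$ of $B$ are real and simple. With $\nu_k=\frac12Y(\mu_k)$, the $(\mu_k,\nu_k)$ are smooth coordinates, and the value of $K$ at $z=\mu_k$ is $4(\nu_k^2-R(\mu_k))$. As $R$ has simple zeros, $\nu^2-R(\mu)$ has nonzero gradient on the ovals. So \eqref{Ksmall} improves Step 3 to $\dist(X(n),\mathcal M)\lesssim\varepsilon$.

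Gronwall's inequality for \eqref{ode} now yields $\tilde\theta\in\T^g$ whose polynomial $A$ satisfies $\|B-A\|_{L^\infty}\lesssim\varepsilon$. By \eqref{qQ}, $\|q-p_{\tilde\theta}\|_{H^{-1}}\lesssim\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:low}}
Lemmas \ref{lem:r} and \ref{lem:rig} give
\[
D_{-1}(q)^2\lesssim\sum_n\varepsilon_n^2\lesssim\cE_{-1}(q).
\]
Let $s\ge0$ and suppose the theorem holds for $s-1$. By \eqref{mono}, $D_{s-1}(q)^2\lesssim\cE_s(q)$. In particular $\|q\|_{s-1,\infty}\lesssim1$, and Lemma \ref{lem:gl} applies. Let $\theta_n$ realise $d_{s-1,n}(q)$. Since $N_s(p_{\theta_n})=0$,
\[
c_s\d_x^{2s}(q-p_{\theta_n})=N_s(q)-\bigl(\tilde N_s(q)-\tilde N_s(p_{\theta_n})\bigr).
\]
We use the elementary bound $\|f\|_{s,n}\lesssim\|\d_x^{2s}f\|_{-s,n}+\|f\|_{s-1,n}$, together with \eqref{Nt} and Lemma \ref{lem:torus}(1). This gives
\[
d_{s,n}(q)\lesssim\|N_s(q)\|_{-s,n}+\sum_me^{-|n-m|}d_{s-1,m}(q).
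\]
Squaring and summing, $D_s(q)^2\lesssim\|N_s(q)\|_{H^{-s}}^2+D_{s-1}(q)^2\lesssim\cE_s(q)$.\qed

\section{The upper bound for the energies}\label{sec:up}

The bound $\cE_s(p_\theta+v)\lesssim\|v\|_{H^s}^2$ follows at once from \eqref{grad} and \eqref{N}. To replace $\|v\|_{H^s}$ by $D_s$, we must show that a drift of the phase costs nothing to first order. This is a second consequence of \eqref{period}.

\begin{thm}\label{thm:up}
Let $s\ge-1$ and $M>0$. There are $b$ and $C$, depending only on $\sE,s,M$, such that every $q\in p_\theta+C_c^\infty$ with $D_s(q)\le M$ satisfies $L_q\ge2-b$ and $\cE_s(q)\le CD_s(q)^2$.
\end{thm}

\subsection{Potentials with two different ends}
By \eqref{period}, the form $\frac12\sum_k\rho_s(\mu_k)\nu_k\,d\mu_k$ has integral zero over each oval. It is therefore the differential of a smooth function $\Phi$ on $\T^g$. Let $q$ be smooth, equal to $p_{\theta_\pm}$ near $\pm\infty$, and $L_q>-b$. We put
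\begin{equation}\label{Eext}
\cE_s(q)=\lim_{\ell\to\infty}\Bigl(\int_{-\ell}^\ell\fe_s(q)\,dx-\Phi(\theta_++\ell\omega)+\Phi(\theta_--\ell\omega)\Bigr).
\end{equation}

\begin{lem}\label{lem:ends}
The limit exists, and it agrees with \eqref{Edef} if $\theta_+=\theta_-$. Let $q_\tau$ be a smooth family of such potentials, equal to $p_{\theta_\pm(\tau)}$ outside a fixed interval. Then $\d_\tau\cE_s(q_\tau)=\int N_s(q_\tau)\dot q_\tau\,dx$.
\end{lem}

\begin{proof}
We first compute on the torus. Differentiating $A(x,\mu_k)=0$ gives
\[
\mu_k'=-\frac{2\nu_k}{\d_zA(\mu_k)},\qquad\dot\mu_k=-\frac{\dot A(\mu_k)}{\d_zA(\mu_k)} .
\]
By \eqref{res},
\[
\fe_s(p_\theta)=\Lambda_{\rho_s}\Bigl[\frac RA\Bigr]=-\sum_k\frac{\rho_s(\mu_k)\nu_k^2}{\d_zA(\mu_k)}=\d_x\Phi(\theta+x\omega).
\]
If $\theta$ depends on $\tau$, the flux in \eqref{var} becomes
\[
-\frac12\Lambda_{\rho_s}\Bigl[yG\,\d_\tau\frac{G'}G\Bigr]
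=-\frac14\Lambda_{\rho_s}\Bigl[\dot A'-\frac{A'\dot A}A\Bigr]
=\frac12\sum_k\rho_s(\mu_k)\nu_k\dot\mu_k=\d_\tau\Phi(\theta+x\omega).
\]
For $q$ as in the lemma, $G(z_j;q)-G(z_j;p_{\theta_\pm})$ decays exponentially at $\pm\infty$, together with its derivatives in $x$ and $\tau$. The formula for $\fe_s(p_\theta)$ therefore gives the first two assertions. The formula for the flux shows that the boundary terms produced by \eqref{var} cancel the derivatives of the terms $\Phi$ in \eqref{Eext}, up to an exponentially small error.
\end{proof}

\subsection{Proof of Theorem \ref{thm:up}}
Let $\theta_n$ realise $d_n=d_{s,n}(q)$. Write $\chi_{<n}=\sum_{m<n}\chi_m$, and similarly for the other inequalities. The potentials
\[
q^{(n)}=\chi_{\le n}\,q+\chi_{>n}\,p_{\theta_n}
\]
equal $p_\theta$ for $n$ very negative and $q$ for $n$ very positive. Let $\theta(\tau)$, $0\le\tau\le1$, be a shortest geodesic from $\theta_{n-1}$ to $\theta_n$. We join $q^{(n-1)}$ to $q^{(n)}$ by
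\[
q_\tau=\chi_{<n}\,q+\chi_{\ge n}\,p_{\theta(\tau)}+\tau\chi_n(q-p_{\theta_n}).
\]
All these potentials satisfy $\|q_\tau\|_{s,\infty}\le C(\sE,s,M)$. By \eqref{form} we can fix $b=b(\sE,s,M)$ such that $L_{q_\tau}\ge2-b$ for all $n$ and $\tau$.

We now apply Lemma \ref{lem:torus}(1). The derivative $\dot q_\tau$ vanishes on $I_l$ for $l\le n-2$, and $\|\dot q_\tau\|_{s,\infty}\lesssim d_{n-1}+d_n$. The difference $q_\tau-p_{\theta(\tau)}$ vanishes on $I_m$ for $m\ge n+2$, while for $m\le n+1$
\[
\|q_\tau-p_{\theta(\tau)}\|_{s,m}\lesssim\sum_{j=m-2}^nd_j .
\]
Since $N_s(p_{\theta(\tau)})=0$, Lemma \ref{lem:ends} and \eqref{N} give
\begin{align*}
|\cE_s(q^{(n)})-\cE_s(q^{(n-1)})|
&\lesssim(d_{n-1}+d_n)\sup_\tau\sum_{l\ge n-1}\|N_s(q_\tau)\|_{-s,l}\\
&\lesssim(d_{n-1}+d_n)\sum_je^{-|n-j|}d_j .
\end{align*}
We sum over $n$ and use $\cE_s(p_\theta)=0$ and Young's inequality. The result is $\cE_s(q)\lesssim\sum_nd_n^2=D_s(q)^2$.\qed

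\end{document}
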